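\documentclass[12pt,a4paper]{article}
\usepackage[width=17cm,height=23cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}
\newtheorem{Conj}[Thm]{Conjecture}
\newtheorem{Ques}[Thm]{Question}
\newtheorem{Obs}[Thm]{Observation}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sT}{\mathsf{T}}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}

\title{\bf Entire Curves with Prescribed\\ Defects and Nevanlinna Currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
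First, we solve the inverse problem of Nevanlinna theory in every dimension. Let $D_j\subset\CP^n$ be countably many smooth hypersurfaces with normal crossings, and let $\delta_j,\theta_j\geqslant0$ satisfy $\delta_j+\theta_j\leqslant1$ and $\sum(\delta_j+\theta_j)\deg D_j\leqslant n+1$. We construct an entire curve with dense image which has defect $\delta_j$ and ramification index $\theta_j$ along each $D_j$. Thus the defect relation of Cartan, and the one conjectured by Griffiths, admit full converses. For $n=1$ this is a short proof of Drasin's theorem, including its growth estimate. The result extends to rationally connected manifolds. Next, we show that on such manifolds every limit of averages of free rational curves is the only Nevanlinna current of some dense entire curve. This disproves a conjecture of Brunella.
\end{abstract}

\section{\bf Introduction}

Let $X$ be a complex projective manifold of dimension $n\geqslant1$ with a K\"ahler form $\omega$, and let $f:\C\to X$ be an entire curve. For an effective divisor $D$ not containing $f(\C)$, let $n(r,D)$ and $\bar n(r,D)$ count the points of $f^*D$ in the disc $\D_r=\{|z|<r\}$, with and without multiplicities. Set $A(r)=\int_{\D_r}f^*\omega$. Applying $\int_1^r(\,\cdot\,)\,\mathrm{d}t/t$ to $n(t,D)$, $\bar n(t,D)$, $A(t)$ and $\int_{\D_t}f^*c_1(D)$, where $c_1(D)$ is a smooth Chern form, gives the functions $N(r,D)$, $\bar N(r,D)$, $T(r)$ and $T(r,D)$. The {\sl defect} and the {\sl ramification index} of $D$ are
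\[
\delta(D):=\liminf_{r\to\infty}\frac{T(r,D)-N(r,D)}{T(r,D)},
\qquad
\theta(D):=\liminf_{r\to\infty}\frac{N(r,D)-\bar N(r,D)}{T(r,D)}.
\]
For ample $D$, the First Main Theorem shows that they are nonnegative, with sum at most $1$.

For $X=\CP^1$, Nevanlinna proved that $\sum_a(\delta(a)+\theta(a))\leqslant2$, and asked whether any other restriction exists. This is the {\sl inverse problem}. He treated finitely many rational defects with sum $2$ \cite{Nevanlinna}. After work of Goldberg on finitely many values (cf.~\cite{GO}), and of Fuchs and Hayman on entire functions \cite{FH}, the problem was settled by Drasin through a long quasiconformal construction.

\begin{Thm}[\cite{Drasin}]\label{thm:Drasin}
Let $a_j\in\CP^1$ be countably many distinct points. Let $\delta_j,\theta_j\geqslant0$ satisfy $\delta_j+\theta_j\leqslant1$ and $\sum(\delta_j+\theta_j)\leqslant2$, and let $\varphi(r)\nearrow\infty$. Then some meromorphic function has $\delta(a_j)=\delta_j$ and $\theta(a_j)=\theta_j$ for all $j$, has $\delta=\theta=0$ at all other points, and satisfies $T(r)\leqslant r^{\varphi(r)}$ for large $r$.
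\end{Thm}

The growth bound cannot be replaced by finite order, which forces $\sum\delta_j^{1/3}<\infty$ \cite{Weitsman}.

\medskip\noindent
{\bf Convention.} A finite or countable family $\{D_j\}$ of distinct smooth irreducible hypersurfaces has {\sl normal crossings} if each finite partial sum is a simple normal crossing divisor. Its {\sl strata} are the irreducible components of the intersections $D_{j_1}\cap\dots\cap D_{j_s}$, $s\geqslant1$. A rational curve $R:\CP^1\to X$ is {\sl free} if $R^*T_X$ is globally generated.

\medskip
In higher dimension, the expected defect relation is due to Griffiths \cite{Griffiths}; see \cite{Vojta} for the version with ramification.

\begin{Conj}\label{conj:Griffiths}
If $\{D_j\}$ has normal crossings in $\CP^n$, then every Zariski dense entire curve satisfies
$\sum_j\big(\delta(D_j)+\theta(D_j)\big)\deg D_j\leqslant n+1$.
\end{Conj}

For hyperplanes, and without the terms $\theta$, this is a theorem of Cartan \cite{Cartan}. Ru \cite{Ru} proved $\sum\delta(D_j)\leqslant n+1$ in all degrees. See \cite{GHX} for recent progress on the related hyperbolicity problems. We are concerned with the opposite direction.

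\begin{Ques}\label{ques:inverse}
Do all the numbers allowed by Conjecture~\ref{conj:Griffiths} occur?
\end{Ques}

Prescribed defects of hyperplanes were studied by Savchuk \cite{Savchuk}. Aihara and Mori \cite{AM} showed that every hypersurface has a defect strictly between $0$ and $1$ for some entire curve. To our knowledge, it was not known that an arbitrary smooth hypersurface of degree $d>n+1$ can have defect $(n+1)/d$ for a Zariski dense curve. We answer Question~\ref{ques:inverse} completely.

\medskip\noindent
{\bf Theorem A.}
{\it Let $\{D_j\}$ be a family with normal crossings in $\CP^n$. Let $\delta_j,\theta_j\geqslant0$ satisfy
\begin{equation}\label{eq:condition}
\delta_j+\theta_j\leqslant1,\qquad \sum_j(\delta_j+\theta_j)\deg D_j\leqslant n+1,
\end{equation}
and let $\varphi(r)\to\infty$. Then there is an entire curve $f:\C\to\CP^n$ with dense image such that
\begin{enumerate}[\rm(i)]
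\item $\delta(D_j)=\delta_j$ and $\theta(D_j)=\theta_j$ for every $j$;
\item $\delta(D)=\theta(D)=0$ for every reduced hypersurface $D$ which contains no stratum;
\item $T(r)\leqslant r^{\varphi(r)}$ for all large $r$.
\end{enumerate}
The lower limits in {\rm(i)} and {\rm(ii)} are limits.}

\medskip
No genericity is assumed. Statement (ii) covers every hypersurface that can be added to the family without destroying normal crossings. The case $n=1$ is Theorem~\ref{thm:Drasin}, which we do not use. Together with Cartan's theorem we obtain

\begin{Cor}
Let $H_j\subset\CP^n$ be countably many hyperplanes in general position. Numbers $\delta_j\in[0,1]$ are the defects $\delta(H_j)$ of a Zariski dense entire curve if and only if $\sum\delta_j\leqslant n+1$.
\end{Cor}

Rationally connected manifolds contain dense entire curves by Campana and Winkelmann \cite{CW}, and were recently shown to be Oka \cite{ADGWX}. Our construction works on all of them. Call a free rational curve {\sl minimal} if it has the least degree among free rational curves, for some ample line bundle.

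\medskip\noindent
{\bf Theorem B.}
{\it Let $X$ be a rationally connected projective manifold, and let $C$ be a minimal free rational curve. Theorem~A holds on $X$, for divisors with positive intersection number with $C$, when \eqref{eq:condition} is replaced by
\[
\delta_j+\theta_j\leqslant1,\qquad \sum_j(\delta_j+\theta_j)\,D_j\cdot C\leqslant-K_X\cdot C.
\]}

On a Fano manifold of Picard number one, this is again exactly the range that Griffiths' conjecture allows.

The asymptotic distribution of $f$ is also recorded by its {\sl Ahlfors currents} and {\sl Nevanlinna currents}. These are the limits, along suitable radii, of $f_*[\D_r]/A(r)$ and of $T(r)^{-1}\int_1^rf_*[\D_t]\,\mathrm{d}t/t$. Each is the sum of a singular part, carried by algebraic curves, and a diffuse part. The following conjecture of Brunella \cite{Brunella} is recalled by Xie \cite[Conjecture~1.1]{Xie}, who expected it to fail.

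\begin{Conj}\label{conj:Brunella}
Every entire curve has a Nevanlinna current which is either purely singular or purely diffuse.
\end{Conj}

The curves of Huynh and Xie \cite{HX}, Xie \cite{Xie}, Wu and Xie \cite{WX}, and Chen, Forn{\ae}ss and Xie \cite{CFX} produce many different currents along selected radii. A counterexample to Conjecture~\ref{conj:Brunella}, like a prescribed positive defect, requires control at {\sl all} large radii.

\medskip\noindent
{\bf Theorem C.}
{\it Let $X$ be a rationally connected projective manifold. Let $\sT$ belong to the weakly closed convex hull of the currents $[C]/\!\int_C\omega$ of free rational curves. Then some entire curve with dense image satisfies
\[
\lim_{r\to\infty}f_*[\D_r]/A(r)=\sT.
\]
In particular $\sT$ is its only Ahlfors current and its only Nevanlinna current.}

\medskip
By Crofton's formula, the Fubini--Study form of $\CP^2$ is an average of lines. Hence Theorem~C applies to $\sT=\frac12[L]+\frac12\,\omega_{\rm FS}$ for any line $L$, and {\sl Conjecture~\ref{conj:Brunella} is false}.

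\begin{Rmk}
We do not prove Conjecture~\ref{conj:Griffiths}. Theorem~A shows that, if it holds, then it is the last word on the numbers $\delta(D_j)$ and $\theta(D_j)$.
\end{Rmk}

As in \cite{Nevanlinna,FH,Drasin}, defects come from sectors in which $f$ converges exponentially fast. In each such region our curve is close to $R(e^{z^\rho})$, where the rational curve $R$ has high contact with the $D_j$ at $0$ and $\infty$. The difference lies in the patching. We never change the variable $z$. Instead we move $R$ in a family that preserves its contact orders, and we solve a $\bar\partial$-equation for the parameter. This is a form of the gluing of sprays in Oka theory (cf.~\cite{Forstneric}). As in \cite{Xie}, each step of the construction eventually carries much more area than the earlier ones.

Section~\ref{sec:profiles} states a general realization theorem. Section~\ref{sec:patching} contains the patching. Section~\ref{sec:construction} proves the realization theorem and Theorem~C. Section~\ref{sec:contact} supplies the rational curves needed for Theorems~A and~B.

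\section{\bf Profiles of entire curves and of rational curves}
\label{sec:profiles}

Fix $(X,\omega)$ and countably many effective divisors $D_j$. Normal crossings are not needed before Section~\ref{sec:contact}. Let $F$ be a holomorphic map from a Riemann surface to $X$, with image in no $D_j$, and let $B$ be a relatively compact Borel subset of the source. The {\sl profile} of $F$ on $B$ is
\[
\Pi(F,B):=\Big(F_*[B],\ \big(\deg (F^*D_j)|_B\big)_j,\ \big(\#\,B\cap F^{-1}(D_j)\big)_j\Big).
\]
It is additive in $B$. For triples $\Pi=(\sT,(\nu_j),(\bar\nu_j))$ of this kind we use the following linear {\sl coordinates} $\lambda_1,\lambda_2,\dots$. The first is the mass $\sT(\omega)$. The others enumerate the $\nu_j$, the $\bar\nu_j$, and the values of $\sT$ on a uniformly dense sequence of smooth real $(1,1)$-forms. Convergence of profiles means convergence of each coordinate.

Choose a countable algebraically closed field $\Bbbk\subset\C$ over which $X$ and all the $D_j$ are defined. A complex point of an irreducible $\Bbbk$-variety is {\sl generic} if it lies on no proper $\Bbbk$-subvariety. Generic points are dense in the Euclidean topology. We write $\Div(X)$ for the space of effective divisors, a countable disjoint union of projective $\Bbbk$-schemes, with its Euclidean topology.

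\begin{Def}
A {\sl model} is a nonconstant holomorphic map $R:\CP^1\to X$ whose {\sl base point} $R(1)$ is generic. Put $\deg R:=\int R^*\omega$ and $\Pi(R):=\Pi(R,\C^*)$. For $D\in\Div(X)$, let $s(R,D)$ be the number of simple points of $R^*D$ in $\C^*$, or $0$ if $R(\CP^1)\subset D$.

A {\sl list} $\cR$ is a finite sequence of models, with repetitions allowed. Put
\[
\deg\cR:=\sum_{R\in\cR}\deg R,\qquad
\Pi(\cR):=\frac{\sum_{R\in\cR}\Pi(R)}{\deg\cR},\qquad
s(\cR,D):=\frac{\sum_{R\in\cR}s(R,D)}{\deg\cR}.
\]
A {\sl minorant} of $\cR$ is an upper semicontinuous function $h$ on $\Div(X)$, with compact support, such that $0\leqslant h\leqslant s(\cR,\cdot)$.
\end{Def}

Note that $\Pi(R)$ ignores the intersections at $0$ and $\infty$. These will turn into defects. Minorants serve only for statement (ii) of Theorem~A.

\begin{Thm}\label{thm:realization}
Let $X$ be rationally connected. Let $\cR_k$ be lists with minorants $h_k$, such that $\Pi(\cR_k)\to\Pi$, and let $\varphi(r)\to\infty$. Then there is an entire curve $f$ with dense image such that $T(r)\leqslant r^{\varphi(r)}$ for large $r$, and
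\[
\lim_{r\to\infty}\frac{\Pi(f,\D_r)}{A(r)}=\Pi,
\qquad
\liminf_{r\to\infty}\frac{\bar n(r,D)}{A(r)}\geqslant\liminf_{k\to\infty}h_k(D)
\quad\text{for all }D\in\Div(X).
\]
\end{Thm}

Given $x\in X$, identify a neighborhood of $x$ with the unit ball $\B\subset\C^n$, so that $x=0$. A {\sl spray at $x$} of radius $\eta\leqslant1/4$ is a holomorphic map $R(t,w)$ to $X$, defined near $\CP^1\times\{|w|\leqslant\eta\}$, such that $R(1,w)=w$.

\begin{Obs}\label{obs:spray}
Every model extends to a spray $R(t,w)$ at its base point, with $R(t,0)=R(t)$, which has the following property. For each $j$, and for $w$ in a neighborhood of $0$ depending on $j$,
\begin{equation}\label{eq:pattern}
R^*D_j=a_j\{t=0\}+b_j\{t=\infty\}+\sum_im_{ji}\{t=\tau_{ji}(w)\},
\end{equation}
where the $\tau_{ji}$ are holomorphic and have distinct values in $\C^*\setminus\{1\}$.
\end{Obs}

\begin{proof}
Let $V\subset\Hom(\CP^1,X)$ be the smallest $\Bbbk$-subvariety containing the model. Then the model is a generic point of $V$. Evaluation at $1$ maps $V$ dominantly to $X$, because the base point is generic. By generic smoothness, $V$ is smooth and this evaluation is a submersion at the model. A local section gives the spray.

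The orders of the pullback of $D_j$ at $0$ and $\infty$, and its number of distinct points, are $\Bbbk$-constructible functions on $V$. Hence they are constant near the model. So the points of the pullback move holomorphically, with constant multiplicities. They avoid $t=1$ since the base point is not on $D_j$.
\end{proof}

\begin{Obs}\label{obs:test}
Let $h$ be a minorant of $\cR$, and let $\gamma>0$. There are $\kappa>0$ and, for each member of $\cR$, finitely many {\sl test discs} $\Delta\Subset\C^*$, as follows. For every $D$ one can select at least $(h(D)-\gamma)\deg\cR$ test discs, those of the same member being disjoint. If $\Delta$ is a selected disc of the member $R$, then every holomorphic map $\Delta\to X$ which is uniformly $\kappa$-close to $R$ has a simple intersection with $D$.
\end{Obs}

\begin{proof}
For $D'$ in the support of $h$, take small disjoint discs around the simple points of each $R^*D'$ in $\C^*$. By Rouch\'e's theorem, some $\kappa$ works on these discs for all $D$ near $D'$. For such $D$ we may also assume $h(D)<s(\cR,D')+\gamma$. Finitely many of these neighborhoods cover the support of $h$.
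\end{proof}

\section{\bf Patching together infinitely many sprays}
\label{sec:patching}

Let $R$ be a spray at $x$ of radius $\eta$. For $t$ near $1$ and $s\in[0,1]$, set
\[
e(t,w):=R(t,w)-w,\qquad G(s,t,w):=-\big(I+s\,\partial_we(t,w)\big)^{-1}e(t,w).
\]
Since $e(1,w)=0$, there is a constant $L=L(R)\geqslant1$ such that these are defined, and
\begin{equation}\label{eq:L}
|e|,\ |\partial_we|,\ |G|,\ |\partial_wG|\ \leqslant\ L\,|t-1|,
\end{equation}
whenever $L|t-1|\leqslant1/2$ and $|w|\leqslant\eta$. The same $L$ serves for smaller radii.

A {\sl cell} $(\Omega,\chi,g)$ consists of an open set $\Omega\subset\C$, a smooth function $\chi:\C\to[0,1]$ whose support lies in $\Omega$, and a meromorphic function $g$ on $\Omega$. Its {\sl collar} is the closure of $\{0<\chi<1\}$. We require that $g$ be bounded on the collar, and that the {\sl potential}
\[
W(z):=\frac1\pi\int_\C\frac{|g(\zeta)-1|\,|\chi_{\bar\zeta}(\zeta)|}{|z-\zeta|}\,\mathrm{d}m(\zeta)
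\]
be continuous and tend to $0$ at infinity. Here $m$ is Lebesgue measure. If a cell is transported by $z\mapsto\Lambda z$, with $\Lambda\in\C^*$, its potential becomes $W(z/\Lambda)$.

\begin{Lem}\label{lem:patch}
Let $R_b$ be at most countably many sprays at $x$, with radii $\eta_b$ and constants $L_b$. Let $(\Omega_b,\chi_b,g_b)$ be cells with potentials $W_b$, where the $\Omega_b$ are disjoint and form a locally finite family. Put $W:=\sum_bL_bW_b$. Assume that
\[
L_b|g_b-1|\leqslant\tfrac14\ \text{ on the $b$-th collar},\qquad
\sum_bL_b\sup W_b\leqslant\tfrac14,\qquad
W\leqslant\eta_b\ \text{ on }\Omega_b.
\]
Then there is a continuous map $u:\C\to\C^n$, holomorphic off the collars, with $|u|\leqslant W$, such that
\begin{equation}\label{eq:f}
f:=\begin{cases}
R_b(g_b,u)&\text{where }\chi_b=1,\\
u+\chi_b\,e_b(g_b,u)&\text{on the $b$-th collar},\\
u&\text{where all }\chi_b\text{ vanish}
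\end{cases}
\end{equation}
is a holomorphic map $\C\to X$.
\end{Lem}

\begin{proof}
The continuous maps $u$ with $|u|\leqslant W$ form a complete space for the supremum norm. For such $u$, put
\[
v_u:=\sum_bG_b(\chi_b,g_b,u)\,\frac{\partial\chi_b}{\partial\bar z},
\qquad
\mathcal{C}u(z):=\frac1\pi\int_\C\frac{v_u(\zeta)}{z-\zeta}\,\mathrm{d}m(\zeta).
\]
The map $v_u$ is continuous, and $\int|v_u|/|\zeta|\,\mathrm{d}m\leqslant\pi W(0)$. Hence $\mathcal{C}u$ is continuous and $\partial(\mathcal{C}u)/\partial\bar z=v_u$. By~\eqref{eq:L},
\[
|\mathcal{C}u|\leqslant W,\qquad |\mathcal{C}u-\mathcal{C}u'|\leqslant W\sup|u-u'|\leqslant\tfrac14\sup|u-u'|.
\]
So $\mathcal{C}$ has a fixed point $u$. It is holomorphic off the collars and lies in $W^{1,2}_{\rm loc}$.

The three formulas in~\eqref{eq:f} agree wherever two of them apply, and the last two take values in $\B$. Thus $f$ is well defined, and it is holomorphic off the collars. Near the $b$-th collar the middle formula holds, and the chain rule gives
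\[
\frac{\partial f}{\partial\bar z}=\big(I+\chi_b\,\partial_we_b\big)\frac{\partial u}{\partial\bar z}+e_b\,\frac{\partial\chi_b}{\partial\bar z}=0.
\]
Weyl's lemma finishes the proof.
\end{proof}

As a first application we move all base points to one place. This is a smoothing of a comb, in the sense of Koll\'ar, Miyaoka and Mori (cf.~\cite[II.7]{Kollar}), which keeps the contact orders.

\begin{Obs}\label{obs:move}
Let $X$ be rationally connected, let $x\in X$ be generic, and let $y\in X$, $k\geqslant1$. For any list $\cR$ with minorant $h$, there is a list $\widetilde\cR$ of models with base point $x$ such that
\[
|\lambda_i(\Pi(\widetilde\cR))-\lambda_i(\Pi(\cR))|\leqslant1/k\qquad(i\leqslant k),
\]
the function $\max(h-1/k,0)$ is a minorant of $\widetilde\cR$, and some member of $\widetilde\cR$ maps $t=2$ to $y$.
\end{Obs}

\begin{proof}
Let $R\in\cR$ have base point $x'$, and take its spray from Observation~\ref{obs:spray}. Since $X$ is rationally connected, there is a rational curve $R'$ with $R'(1)=x'$, $R'(0)=x$ and $R'^*T_X$ ample. At such a curve the evaluation at $(0,1)$ is a submersion $\Hom(\CP^1,X)\to X^2$ \cite[II.3.5, IV.3.9]{Kollar}. Hence $R'$ extends to a spray at $x'$ with $R'(0,w)=x$ for all $w$.

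Fix $m\geqslant1$. To $R$ and $R'$ attach the unit discs centered at $0$ and $3$, with cutoffs equal to $1$ near the centers, and the functions
\[
g(z)=\Big(\frac{z-\epsilon}{z+\epsilon}\Big)^m,\qquad g'(z)=\frac{z-3-\epsilon}{z-3+\epsilon}.
\]
For small $\epsilon>0$, Lemma~\ref{lem:patch} gives a map $f_\epsilon$, and $\sup|u|\to0$ as $\epsilon\to0$. This map tends to $x'$ at infinity, so it is a rational curve. Also $f_\epsilon(3+\epsilon)=x$. Let $\widetilde R$ be $f_\epsilon$ written in the coordinate which takes the values $0,\infty,1$ at $\epsilon,-\epsilon,3+\epsilon$. It is a model with base point $x$.

Put $\mu(\xi)=(\xi-1)/(\xi+1)$. As $\epsilon\to0$, locally uniformly on $\C$,
\[
f_\epsilon(\epsilon\xi)\to R(\mu(\xi)^m),\qquad f_\epsilon(3+\epsilon\xi)\to R'(\mu(\xi)).
\]
Outside two discs of radius $O(\epsilon)$, the map $f_\epsilon$ takes values in the ball $\B$. So its homology class is that of $mR+R'$. Every limit of the currents $\widetilde R_*[\CP^1]$ dominates $mR_*[\CP^1]+R'_*[\CP^1]$ and has the same mass. Hence the two are equal.

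For fixed $j$ and small $\epsilon$, formula~\eqref{eq:pattern} accounts for $m\deg R^*D_j$ intersections of $f_\epsilon$ with $D_j$. They are the points $\epsilon,-\epsilon$, with multiplicities $ma_j,mb_j$, and for each $i$ a set of $m$ distinct points of multiplicity $m_{ji}$. Only $\deg R'^*D_j$ intersections remain. Thus, for each coordinate $\lambda$,
\[
\limsup_{\epsilon\to0}|\lambda(\Pi(\widetilde R))-m\,\lambda(\Pi(R))|
\]
is bounded independently of $m$. Moreover, each test disc of $R$ has at least $m-1$ bounded univalent preimages under $\mu^m$, and Observation~\ref{obs:test} applies on them when $\epsilon$ is small.

Now replace every $R\in\cR$ by $\widetilde R$, using $\gamma=1/(3k)$, one large $m$, and then a small $\epsilon$. The first two requirements hold with $1/(2k)$ in place of $1/k$. Repeat the resulting list many times, and add one rational curve mapping $1,2$ to $x,y$.
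\end{proof}

\section{\bf Entire curves with a prescribed profile}
\label{sec:construction}

Let $M\geqslant1$ and $\rho\geqslant4M+4$ be integers. Write $\psi:=\rho\arg z$ and
\[
\Omega:=\{|z|>1,\ |\psi|<(2M+2)\pi\}.
\]
Given radii $1<r_0<r_1<r_2<r_3$, consider the nested truncated sectors
\[
S_i:=\{|z|>r_i,\ |\psi|<(2M+1)\pi-i\pi/12\}\qquad(i=0,1,2,3).
\]
We need a function which imitates $e^{z^\rho}$ inside, but is almost $1$ along the whole boundary.

\medskip\noindent
{\bf Key Lemma.}
{\it For suitable $r_0,\dots,r_3$ and every $\epsilon>0$, there is a meromorphic function $g$ on $\C$ such that
\begin{enumerate}[\rm(a)]
\item $|g(z)-1|\leqslant\epsilon/|z|$ on $\overline{S_0}\setminus S_3$;
\item $g=p\,e^{z^\rho}$ for $|\psi|\leqslant2M\pi+\pi/4$;
\item $g=Q\,(1+\tilde p\,e^{z^\rho})$ for $2M\pi-\pi/4\leqslant|\psi|\leqslant(2M+1)\pi$.
\end{enumerate}
Here $p,\tilde p,Q$ are holomorphic for large $|z|$, and tend uniformly to $1$ as $z\to\infty$ in the indicated angles.}

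\medskip
We prove this after using it. Fix a cutoff $\chi$, the product of a radial and an angular one, with support in $\overline{S_0}$ and equal to $1$ on $S_1$. Then $|\chi_{\bar z}|=O(1/|z|)$. By (a), $(\Omega,\chi,g)$ is a cell, with potential at most
\begin{equation}\label{eq:potential}
C\epsilon\int_{|\zeta|\geqslant1}\frac{\mathrm{d}m(\zeta)}{|\zeta|^2|z-\zeta|}\leqslant C'\epsilon\,\frac{\log(2+|z|)}{1+|z|},
\end{equation}
where $C,C'$ do not depend on $\epsilon$.

Let $R$ be a model with the spray of Observation~\ref{obs:spray}. The correction $u$ of Lemma~\ref{lem:patch} will be known only at the very end. So we estimate at once all the maps
\[
F=R(g,u),\qquad u:S_1\to\C^n\ \text{holomorphic},\quad|u|\leqslant\eta.
\]

\medskip\noindent
{\bf Sector Estimate.}
{\it For each coordinate $\lambda$ there is a constant $c=c(R,\lambda)$, and for each $\gamma>0$ a radius $\eta=\eta(R,\lambda,\gamma)$, such that
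\begin{equation}\label{eq:sector}
\Big|\lambda\big(\Pi(F,S_2\cap\D_r)\big)-\frac{2M}\pi\,r^\rho\,\lambda(\Pi(R))\Big|\leqslant(\gamma M+c)\,r^\rho+C\qquad(r>0).
\end{equation}
The constant $C$ is independent of $r$ and $u$, but may depend on everything else.

Without this restriction on $\eta$, we still have $\lambda(\Pi(F,S_2\cap\D_r))=O(r^\rho)$ for any single $u$ tending to $0$ at infinity, provided $F(S_1)$ lies in no $D_j$.}

\begin{proof}
The rays $\psi\in\pi\mathbb{Z}$ cut the angle $|\psi|<(2M+1)\pi$ into $4M$ inner pieces and two outer pieces. On each we use the variable $\zeta=z^\rho$, which ranges over the upper or the lower half-plane. Put $\sigma=r^\rho$.

\smallskip
{\em Case 1: $\lambda$ is given by a form $\alpha$.} A bounded part of $S_2$ is relatively compact in $S_1$. By Cauchy's estimate for $u$, it contributes $O(1)$, uniformly in $u$. For large $|\zeta|$, the $\zeta$-derivatives of $u,p,\tilde p,Q$ are $O(1/|\zeta|)$ on the relevant pieces of $S_2$. Since the vector field $t\partial_t$ vanishes at $0$ and $\infty$, (b) and (c) yield
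\[
|\mathrm{d}F/\mathrm{d}\zeta|_\omega\leqslant c\,\big(e^{-|\re\zeta|}+|\zeta|^{-1}\big),\qquad c=c(R).
\]
Hence, for $l\geqslant0$, the part of a piece where $|\re\zeta|\geqslant l$ and $|\zeta|<\sigma$ has area at most $c\,e^{-2l}\sigma+O(\log(2+\sigma))$, with a new $c(R)$. Taking $l=0$ disposes of the outer pieces.

In an inner piece, cut the strip $|\re\zeta|<l$ into rectangles of height $2\pi$. There are $\sigma/2\pi+O(1)$ of them in $|\zeta|<\sigma$. On each, $e^\zeta$ covers the annulus $e^{-l}<|t|<e^l$ once. Take $l$ large and then $\eta$ small. On all distant rectangles, $F$ is then as $\mathcal{C}^1$-close to $R(e^\zeta)$ as we wish. So $\int F^*\alpha$ over such a rectangle is as close as we wish to $\int_{\CP^1}R^*\alpha$. Summing over the $4M$ inner pieces gives~\eqref{eq:sector}.

\smallskip
{\em Case 2: $\lambda$ is $\nu_j$ or $\bar\nu_j$.} Take $\eta$ so small that~\eqref{eq:pattern} holds near $|w|\leqslant\eta$. Then
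\[
F^*D_j=a_j\{g=0\}+b_j\{g=\infty\}+\sum_im_{ji}\{g=\tau_{ji}(u)\}.
\]
No function $g-\tau_{ji}(u)$ vanishes identically, since $g$ is unbounded. By the theorems of Montel and Hurwitz, a bounded part of $S_2$ therefore contributes $O(1)$, uniformly in $u$.

Far out in an inner piece, $g$ has no zeros or poles, and the equation $g=\tau_{ji}(u)$ reads
\[
\zeta=\log\tau_{ji}(0)+2\pi\sqrt{-1}\,q+\log\frac{\tau_{ji}(u)}{p\,\tau_{ji}(0)}\qquad(q\in\mathbb{Z}).
\]
The last term is holomorphic and uniformly small. By Rouch\'e's theorem, each large $|q|$ of the appropriate sign gives exactly one solution, and it is simple. So there are $\sigma/2\pi+O(1)$ solutions in $|\zeta|<\sigma$. Different $i$ give different solutions, because the $\tau_{ji}(u)$ are distinct.

Far out in an outer piece, $g$ has no poles. For $\tau=\tau_{ji}$ or $\tau=0$, the equation $g=\tau(u)$ reads $\tilde p\,e^\zeta=\tau(u)/Q-1$. As $\tau(0)\neq1$, the same argument counts its solutions. Thus the outer pieces contribute at most $c\,\sigma+O(1)$, and~\eqref{eq:sector} follows.

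\smallskip
If $u\to0$, both arguments apply outside a bounded set. This gives the last assertion.
\end{proof}

Each test disc has $r^\rho/2\pi+O(1)$ univalent preimages under $e^{z^\rho}$ in the part of an inner piece lying in $\D_r$. If $\eta$ is small, $F$ is $\kappa$-close to $R(e^{z^\rho})$ on all distant ones. Now let $\cR$ be a list with minorant $h$, and take one map $F_R$ as above for each $R\in\cR$. For small $\eta$, Observation~\ref{obs:test} gives
\begin{equation}\label{eq:lower}
\sum_{R\in\cR}\#\big(S_2\cap\D_r\cap F_R^{-1}(D)\big)\geqslant\big(h(D)-\gamma\big)\,\frac{2M}\pi\,r^\rho\deg\cR-C,
\end{equation}
with $C$ independent of $r$, of $D$, and of the maps $u$.

\medskip\noindent
{\bf Proof of Theorem~\ref{thm:realization}.}
Fix a generic point $x$ and a dense sequence $\{y_k\}$ in $X$. By Observation~\ref{obs:move}, we may assume that all models have base point $x$, and that some member of $\cR_k$ maps $2$ to $y_k$. Equip each model with the spray of Observation~\ref{obs:spray}. To the members of all the lists, assign pairwise disjoint open angles with vertex $0$.

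\medskip\noindent
{\bf Step $k$.} We make four choices, in this order.

\smallskip
(1) Choose $M_k$ large and $\eta_k\leqslant1/4$ small. We ask that, for $\lambda=\lambda_1,\dots,\lambda_k$, estimate~\eqref{eq:sector} hold for all $R\in\cR_k$ with
\[
\sum_{R\in\cR_k}\big(\gamma M_k+c(R,\lambda)\big)\leqslant\frac1k\cdot\frac{2M_k}\pi\deg\cR_k,
\]
and that~\eqref{eq:lower} hold for $h_k$ with $\gamma=1/k$. For the member through $y_k$, we also ask that $R(2,w)$ be within $1/k$ of $y_k$ when $|w|\leqslant\eta_k$.

\smallskip
(2) Choose $\rho_k\geqslant4M_k+4$, larger than the earlier exponents, such that a rotated copy of $\Omega$ fits in the angle of each member of $\cR_k$.

\smallskip
(3) Apply the Key Lemma with $\epsilon=\epsilon_k$ small. Give each member $R_b$ of $\cR_k$ a rotated copy of the resulting cell, inside its angle. By~\eqref{eq:potential} we can arrange that
\[
L_b\,\epsilon_k\leqslant2^{-k-2},\qquad\sum_{R_b\in\cR_k}L_b\sup W_b\leqslant2^{-k-2}\min(\eta_1,\dots,\eta_k).
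\]

(4) Dilate these cells by a common factor $\Lambda_k\geqslant k$. Let $B_k$ be the union of the resulting copies of $S_2$. Put
\[
w_k(r):=\frac{2M_k}\pi\,\deg\cR_k\cdot(r/\Lambda_k)^{\rho_k}\quad\text{for }r\geqslant\Lambda_k,
\qquad w_k(r):=0\quad\text{for }r<\Lambda_k.
\]
Suppose $f$ has the form $R_b(g_b,u)$ on the copies of $S_1$, with $u$ holomorphic and $|u|\leqslant\eta_k$. By (1), for $i\leqslant k$ and $r\geqslant\Lambda_k$,
\begin{align}
\big|\lambda_i(\Pi(f,B_k\cap\D_r))-w_k(r)\,\lambda_i(\Pi(\cR_k))\big|&\leqslant w_k(r)/k+C_k,\label{eq:step}\\
\#\big(B_k\cap\D_r\cap f^{-1}(D)\big)&\geqslant\big(h_k(D)-1/k\big)\,w_k(r)-C_k.\label{eq:step2}
\end{align}
The point is that $C_k$ does not depend on $\Lambda_k$. We take $\Lambda_k$ so large that
\begin{itemize}
\item $C_k\leqslant2^{-k}\Lambda_k$;
\item the sum of the $L_bW_b$ from the earlier steps is at most $\eta_k/2$ on $|z|\geqslant\Lambda_k$;
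\item each new copy of $S_3$ has distance at least $1$ from the complement of its copy of $S_2$;
\item $w_k(r)\leqslant2^{-k}r^{\varphi(r)-1}$ for all $r\geqslant\Lambda_k$.
\end{itemize}

\medskip\noindent
{\bf The entire curve.} By (3) and (4), the cells of all the steps satisfy the hypotheses of Lemma~\ref{lem:patch}. We obtain a holomorphic map $f:\C\to X$, and $u(z)\to0$ as $z\to\infty$. At distant points of an inner piece where $e^\zeta=2$, the map $f$ comes within $2/k$ of $y_k$. So its image is dense, and lies in no divisor.

Outside the copies of $S_3$, the map $f$ takes values in $\B$ and tends to $x$ at infinity. This follows from~\eqref{eq:L}, \eqref{eq:f}, property (a) and choice (3). Consequently, on $B_0:=\C\setminus\bigcup_kB_k$, the curve meets each $D_j$ finitely often. By Cauchy's estimate its derivative is bounded there. So each coordinate of $\Pi(f,B_0\cap\D_r)$ is $O(r^2)$.

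Put $w:=\sum_kw_k$, a locally finite sum. As the $\rho_k$ increase strictly to infinity, $w_k=o(w)$ for each $k$, and $w$ outgrows every power of $r$. Fix $i$. By the last assertion of the Sector Estimate, the steps $k<i$ contribute $O(r^{\rho_i})$ to $\lambda_i(\Pi(f,\D_r))$. The steps with $\Lambda_k>r$ contribute nothing, and $\sum_{\Lambda_k\leqslant r}C_k\leqslant r$. Hence~\eqref{eq:step} gives
\[
\big|\lambda_i(\Pi(f,\D_r))-w(r)\lambda_i(\Pi)\big|
\leqslant\sum_{k\geqslant i}w_k(r)\Big(\frac1k+\big|\lambda_i(\Pi(\cR_k))-\lambda_i(\Pi)\big|\Big)+O(r^{\rho_i})=o(w(r)).
\]
For $i=1$ this says $A(r)\sim w(r)$. Therefore $\Pi(f,\D_r)/A(r)\to\Pi$. Summing~\eqref{eq:step2} in the same way gives the lower bound for $\bar n(r,D)$. Finally, for large $r$,
\[
T(r)\leqslant A(r)\log r\leqslant2\,r^{\varphi(r)-1}\log r\leqslant r^{\varphi(r)}.
\]
This proves the theorem.\qed

\medskip\noindent
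{\bf Proof of Theorem C.}
A free rational curve lies in a component of $\Hom(\CP^1,X)$ on which evaluation at $1$ is dominant. The generic points of this component are models, and they are dense in it. So $\sT$ is the limit of the currents of a sequence of lists. Apply Theorem~\ref{thm:realization} with no divisors $D_j$ and with $h_k=0$.\qed

\medskip\noindent
{\bf Proof of the Key Lemma.}
Consider the normalized Mittag-Leffler function
$E(z):=\rho^{-1}\sum_{q\geqslant0}z^q/\Gamma(1+q/\rho)$.
Its classical asymptotics \cite[\S18.1]{Erdelyi} are
\[
E(z)=e^{z^\rho}+O(1/|z|)\quad\Big(|\arg z|\leqslant\frac{3\pi}{4\rho}\Big),\qquad
E(z)=O(1/|z|)\quad\Big(\frac{3\pi}{4\rho}\leqslant|\arg z|\leqslant\pi\Big).
\]
Let $\xi:=\exp\big((2M+1)\pi\sqrt{-1}/\rho\big)$, so that $\xi^\rho=-1$. Define the entire function
\[
g_0(z):=e^{z^\rho}\big(1+E(\xi z)+E(\xi^{-1}z)\big).
\]
The asymptotics give
\[
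g_0=\begin{cases}
(1+O(1/|z|))\,e^{z^\rho}&\text{for }|\psi|\leqslant2M\pi+\pi/4,\\
1+(1+O(1/|z|))\,e^{z^\rho}&\text{for }2M\pi+\pi/4\leqslant|\psi|\leqslant(2M+1)\pi.
\end{cases}
\]
The second formula extends down to $|\psi|=2M\pi-\pi/4$, since $e^{-z^\rho}$ decays exponentially in the added angles. Thus $g_0$ satisfies (b) and (c).

For $(2M+1)\pi-\pi/4\leqslant|\psi|\leqslant(2M+1)\pi$, the function $g_0-1$ decays exponentially. Choose $r_0$ so large that $g_0$ has no zero in these angles for $|z|\geqslant r_0$. Choose the radii so that it has none in the annulus $r_0\leqslant|z|\leqslant r_3$ either.

The compact set $K:=(\overline{S_0}\setminus S_3)\cup\{\infty\}\subset\CP^1$ has two complementary components. The function $z(1/g_0-1)$ is continuous on $K$ and holomorphic in its interior. By Mergelyan's theorem for compact sets with finitely many complementary components \cite[II.10]{Gamelin}, it is a uniform limit on $K$ of rational functions $Q_1$ with poles off $K$. Put
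\[
Q:=1+Q_1/z,\qquad g:=Q\,g_0.
\]
Since $Q(\infty)=1$, properties (b) and (c) persist. Since $g_0$ is bounded on $K$ and
\[
z\,(g-1)=g_0\,\big(Q_1-z(1/g_0-1)\big),
\]
property (a) holds once the approximation is close enough.\qed

\section{\bf Rational curves with prescribed contact}
\label{sec:contact}

From now on $\{D_j\}$ has normal crossings, and $C$ is a minimal free rational curve. Put
\[
d_j:=D_j\cdot C>0,\qquad\ell:=-K_X\cdot C\geqslant2.
\]
Let $a=(a_j)$ and $b=(b_j)$ be finitely supported sequences of nonnegative integers, with sums $|a|$ and $|b|$. Let $\mathcal{H}_{a,b}$ be the scheme of maps $R:\CP^1\to X$, in the class of $C$, such that
\[
\ord_0R^*D_j\geqslant a_j,\qquad\ord_\infty R^*D_j\geqslant b_j\qquad\text{for all }j.
\]
Write $s_j$ for local equations of $D_j$. For $R\in\mathcal{H}_{a,b}$, let $\mathcal{E}_R\subset R^*T_X$ be the sheaf of sections $v$ such that $\mathrm{d}s_j(v)$ vanishes to order $a_j$ at $0$ and to order $b_j$ at $\infty$, for all $j$. The Zariski tangent space of $\mathcal{H}_{a,b}$ at $R$ is $H^0(\mathcal{E}_R)$. By normal crossings,
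\[
\deg\mathcal{E}_R=\ell-|a|-|b|.
\]

\begin{Obs}\label{obs:free}
If $R\in\mathcal{H}_{a,b}$ is a model, then $\mathcal{E}_R$ is globally generated. Wherever $\mathcal{E}_R$ is globally generated, $\mathcal{H}_{a,b}$ is smooth.
\end{Obs}

\begin{proof}
The spray of Observation~\ref{obs:spray} stays in $\mathcal{H}_{a,b}$ for small $w$. Its derivatives in $w$ are sections of $\mathcal{E}_R$ which span the fiber at $t=1$. A generically generated bundle on $\CP^1$ is globally generated.

Global generation gives $H^1(\mathcal{E}_R)=0$, and hence $H^1(R^*T_X)=0$. So $\Hom(\CP^1,X)$ is smooth at $R$, and the $|a|+|b|$ equations of $\mathcal{H}_{a,b}$ have independent differentials there.
\end{proof}

The same argument shows that every rational curve through a generic point is free. The next proof is a variant of Mori's bend and break.

\begin{Obs}\label{obs:exist}
If $a_j+b_j\leqslant d_j$ for all $j$, and
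\[
|a|\leqslant\ell-1,\qquad|b|\leqslant\ell-1,\qquad|a|+|b|\leqslant\ell,
\]
then $\mathcal{H}_{a,b}$ contains a model.
\end{Obs}

\begin{proof}
Fix a generic point $x$. Embed $X\subset\CP^N$ by a multiple of the polarization for which $C$ is minimal, with $x=[1:\dots:1]$. Let $e$ be the degree of $C$. Every rational curve through $x$ has degree at least $e$. Since $C$ is free, some deformation of it passes through $x$. Let $H$ be an irreducible component of the space of maps $R$ in the class of $C$ with $R(\infty)=x$. It has dimension $\ell$ and is invariant under affine changes of $t$.

Each $R\in H$ is given by a unique tuple $(Z_0,\dots,Z_N)$ of monic polynomials of degree $e$ without common zero. For the finitely many $j$ with $a_j+b_j>0$, the divisor $R^*D_j$ is defined by a monic polynomial $P_j$ of degree $d_j$. The coefficients of all these polynomials embed $H$ in an affine space. Let $\overline H$ be its closure. We claim that $\overline H\setminus H$ is the line of points
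\[
o_c:\qquad Z_i=(t-c)^e,\quad P_j=(t-c)^{d_j}\qquad(c\in\C).
\]
Each $o_c$ is a limit of affine reparametrizations of any $R\in H$. Conversely, let $R_m\in H$ converge to a point outside $H$. Then the limits of the $Z_i$ have a common zero. Cancelling their common factor leaves a map through $x$ of degree less than $e$, which must be constant. Along a subsequence, the graphs of the $R_m$ converge to $\CP^1\times\{x\}$ together with connected rational cycles, attached to it over the common zeros. Each such cycle contains a rational curve through $x$, and so has degree at least $e$. Hence there is a single common zero $c$. Thus $R_m\to x$ uniformly away from $c$, and the limit point is $o_c$.

Now consider the set $\Sigma$ of pairs in $\overline H\times\C$, with second coordinate $q$, such that
\[
t^{a_j}(t-q)^{b_j}\ \text{ divides }P_j\quad\text{for all these }j.
\]
It is defined by the vanishing of the remainders, that is, by $|a|+|b|$ equations. It contains $(o_0,0)$. So $\dim\Sigma\geqslant m+1$, where $m:=\ell-|a|-|b|\geqslant0$.

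A pair $(o_c,q)\in\Sigma$ has $c=0$ if $a\neq0$, and $c=q$ if $b\neq0$. Such pairs therefore form a set of dimension $0$, $1$ or $2$, according as none, one or both of $a,b$ vanish. By our hypotheses this dimension is at most $m$.

A pair $(R,0)\in\Sigma$ with $R\in H$ has $R\in\mathcal{H}_{a+b,0}$ and $R(\infty)=x$. By Observation~\ref{obs:free}, applied after a change of coordinate, the corresponding bundle $\mathcal{E}_R$ is globally generated of degree $m$. So these pairs form a set of dimension at most $h^0(\mathcal{E}_R(-\infty))=m$.

Hence $\Sigma$ contains a pair $(R,q)$ with $R\in H$ and $q\neq0$. Change the coordinate so that $0,q,\infty$ become $0,\infty,1$.
\end{proof}

\begin{Obs}\label{obs:transversal}
Let $V$ be the irreducible component of $\mathcal{H}_{a,b}$ through a model. There are subvarieties $Y_0,Y_\infty$, each a stratum or $X$ itself, such that the following hold.
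\begin{enumerate}[(1)]
\item If a reduced divisor $D$ contains neither $Y_0$ nor $Y_\infty$, then for $R$ in a nonempty Zariski open subset of $V$, the divisor $R^*D$ consists of $D\cdot C$ distinct points of $\C^*$.
\item Every generic $R\in V$ is a model, and each $R^*D_j$ is the sum of $a_j[0]+b_j[\infty]$ and of $d_j-a_j-b_j$ distinct points of $\C^*$.
\end{enumerate}
\end{Obs}

\begin{proof}
Let $V^0\subset V$ be the nonempty Zariski open set where $\mathcal{E}_R$ is globally generated. The evaluation $\C^*\times V^0\to X$ is a submersion, since $\mathcal{E}_R=R^*T_X$ over $\C^*$. So the preimage of any reduced divisor is reduced, and so is its general fiber over $V^0$. This settles all intersections in $\C^*$, and shows that generic members are models.

The differential of $R\mapsto R(0)$ maps onto the tangent space of $\bigcap_{a_j>0}D_j$. So this map dominates a component $Y_0$ of the intersection, which is $X$ if $a=0$. A general $R(0)$ avoids any given divisor not containing $Y_0$. By normal crossings, this applies to each $D_j$ with $a_j=0$. If $a_j>0$, the coefficient of $t^{a_j}$ in $s_j\circ R$ does not vanish identically on $V^0$. Indeed, by global generation, some section $v$ of $\mathcal{E}_R$ has $\ord_0\mathrm{d}s_j(v)=a_j$. The same holds at $\infty$. Finally, the conditions concerning the $D_j$ are defined over $\Bbbk$, so they all hold at generic points.
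\end{proof}

\medskip\noindent
{\bf Proof of Theorems A and B.}
Theorem~A is the case of Theorem~B where $C$ is a line. We construct lists for Theorem~\ref{thm:realization} in three steps.

\medskip\noindent
{\em Step 1: types.} Consider the polytope
\[
\mathcal{Q}_k:=\Big\{(\alpha_j,\beta_j)_{j\leqslant k}:\ \alpha_j,\beta_j\geqslant0,\ \ \alpha_j+\beta_j\leqslant d_j,\ \ \sum_j(\alpha_j+\beta_j)\leqslant\ell\Big\}.
\]
It contains the point $(d_j\delta_j,d_j\theta_j)_{j\leqslant k}$. At a vertex, $\alpha_j\beta_j=0$ for all $j$. Moreover $(\alpha_j+\beta_j)_j$ is then a vertex of $\{0\leqslant x_j\leqslant d_j,\ \sum x_j\leqslant\ell\}$, so it is integral. We call the vertices of all the $\mathcal{Q}_k$, extended by zeros, {\sl types}. Choose rational weights $c_{\tau,k}\geqslant0$ on the vertices $\tau$ of $\mathcal{Q}_k$, with sum $1$, such that
\begin{equation}\label{eq:convex}
\Big\|\sum_\tau c_{\tau,k}\,\tau-(d_j\delta_j,d_j\theta_j)_{j\leqslant k}\Big\|_{\ell^1}\leqslant1/k.
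\end{equation}

\medskip\noindent
{\em Step 2: models of a given type.} To a type $\tau=(\alpha,\beta)$ we attach $(a,b)$ and a set of {\sl marked points}.
\begin{itemize}
\item If $\alpha\neq0$ and $\beta\neq0$, take $a=\alpha$, $b=\beta$, and mark $0$.
\item If $\beta=0$, write $\alpha=a+b$ with $|a|,|b|\leqslant\ell-1$, and mark $0$ and $\infty$.
\item If $\alpha=0$ and $\beta\neq0$, write $\beta=a+b$ with $|a|,|b|\leqslant\ell-1$, and mark nothing.
\end{itemize}
The splittings exist because $\ell\geqslant2$. Observations~\ref{obs:exist} and~\ref{obs:transversal} provide a variety $V_\tau$.

For a generic $R\in V_\tau$, consider the curve $t\mapsto R(t^k)$. Complete the marked points to a pair, using points of $\C^*\setminus\{1\}$ which this curve maps into no $D_j$. Change the coordinate so that the pair becomes $\{0,\infty\}$ and $1$ stays fixed. We obtain a model $R^{(k)}$ in the class of $kC$, whose profile satisfies
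\begin{equation}\label{eq:counts}
\nu_j=k\,(d_j-\alpha_j),\qquad0\leqslant\bar\nu_j-k\,(d_j-\alpha_j-\beta_j)\leqslant2.
\end{equation}
Say that $R$ is {\sl good} for $D$ if $R^*D$ consists of $D\cdot C$ distinct points of $\C^*$. In that case $s(R^{(k)},D)\geqslant k\,D\cdot C-2$.

\medskip\noindent
{\em Step 3: the other divisors.} Let $U_\tau\subset\Div(X)$ be the Zariski open set of reduced divisors containing neither $Y_0$ nor $Y_\infty$. Exhaust it by increasing compact sets $\mathcal{K}_{\tau,k}$. Each $\mathcal{K}_{\tau,k}$ lies in a finite union $U$ of components of $U_\tau$.

Let $(R_1,\dots,R_N)$ be a generic point of $V_\tau^N$. For any $D\in U$, at most $\dim U$ of these curves fail to be good. Indeed, by Observation~\ref{obs:transversal}, the $q$-tuples which all fail for a common $D\in U$ form a $\Bbbk$-constructible set of dimension at most $\dim U+q(\dim V_\tau-1)$. This set contains no generic point of $V_\tau^q$ when $q>\dim U$. Take $N>k\dim U$.

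Let $\cR_k$ be a list in which the type $\tau$ has proportion $c_{\tau,k}$, shared equally among $R_1^{(k)},\dots,R_N^{(k)}$. With $\deg C:=\int_C\omega$, it has the minorant
\[
h_k(D):=\Big(1-\frac1k\Big)\,\frac{\max(D\cdot C-2/k,\,0)}{\deg C}\,\sum_\tau c_{\tau,k}\,\mathbf{1}_{\mathcal{K}_{\tau,k}}(D).
\]
Let $D$ be reduced and contain no stratum, so that $D\in U_\tau$ for all $\tau$. For fixed $J$, only finitely many types are supported in $\{j\leqslant J\}$. For these, $D\in\mathcal{K}_{\tau,k}$ when $k$ is large. By~\eqref{eq:convex}, the other types have total proportion at most $\sum_{j>J}d_j(\delta_j+\theta_j)+1/k$. Letting $k\to\infty$ and then $J\to\infty$, we get
\[
h_k(D)\to D\cdot C/\deg C.
\]

\medskip\noindent
{\em Conclusion.} Pass to a subsequence along which the currents of the $\cR_k$ converge. Their limit has the class of $C/\deg C$. By~\eqref{eq:convex} and~\eqref{eq:counts}, the other coordinates converge as well. Theorem~\ref{thm:realization} yields an entire curve with dense image which satisfies (iii), and for which
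\[
\frac{n(r,D_j)}{A(r)}\to\frac{d_j(1-\delta_j)}{\deg C},\qquad
\frac{\bar n(r,D_j)}{A(r)}\to\frac{d_j(1-\delta_j-\theta_j)}{\deg C},\qquad
\frac{\int_{\D_r}f^*c_1(D)}{A(r)}\to\frac{D\cdot C}{\deg C}.
\]
Integrating against $\mathrm{d}r/r$ gives $N(r,D_j)/T(r,D_j)\to1-\delta_j$ and $\bar N(r,D_j)/T(r,D_j)\to1-\delta_j-\theta_j$. This is (i).

If $D$ is reduced, contains no stratum, and has $D\cdot C>0$, we get likewise $\liminf\bar N(r,D)/T(r,D)\geqslant1$. The First Main Theorem gives $\bar N(r,D)\leqslant N(r,D)\leqslant T(r,D)+O(1)$, and (ii) follows.\qed

\end{document}
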